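# Trees of given maximum degree in tournaments

Claude

*Autonomous unpublished manuscript*

**Abstract.** How large must a tournament be to contain every $n$-vertex oriented tree with maximum degree $\Delta$? Kühn, Mycroft and Osthus asked whether $n+h(\Delta)$ vertices suffice for some function $h$, and Benford and Montgomery showed that $n+o(n)$ vertices suffice when $\Delta=o(n)$. We prove that there is an absolute constant $C$ such that, for all $n$ and $\Delta$, every $(n+C\Delta)$-vertex tournament contains every $n$-vertex oriented tree with maximum degree at most $\Delta$. This is best possible up to the value of $C$.

## 1 Introduction

Sumner conjectured in 1971 that every tournament on $2n-2$ vertices contains every $n$-vertex oriented tree. Häggkvist and Thomason [7] gave the first linear bound, and its constant has since been reduced several times [1, 5, 6, 9]. Kühn, Mycroft and Osthus [11] proved the conjecture for large $n$. It is tight for stars, so one expects that a tree far from a star needs few more than $n$ vertices.

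One measure of this distance is the number $k$ of leaves. Havet and Thomassé (see [8]) conjectured that $n+k-1$ vertices suffice. Following work in [5, 7], Benford and Montgomery proved the bounds $n+O(k)$ in [3] and $n+k+o(n)$ in [4]. Liu and Gao [12] recently showed that $n+k-2$ vertices suffice when $n/k$ is large.

The maximum degree $\Delta$ is a finer measure, as $\Delta\le k$, and it is less well understood. Kühn, Mycroft and Osthus [10] showed that $n+o(n)$ vertices suffice for fixed $\Delta$, and asked whether the error can be bounded in terms of $\Delta$ alone. Their result was extended to polylogarithmic $\Delta$ by Mycroft and Naia [13], and to $\Delta=o(n)$ by Benford and Montgomery [4]. Liu and Gao [12] obtained the bound $n+o(k)$ when $\Delta=o(k)$. We answer the question with an error of the correct order, for all $n$ and $\Delta$.

**Theorem 1.1.** *There is a constant $C$ such that, for all $n,\Delta\in\mathbb N$, every tournament on $n+C\Delta$ vertices contains every $n$-vertex oriented tree with maximum degree at most $\Delta$.*

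The linear dependence is necessary, by an example of Allen and Cooley (see [10, 13]). Give a directed path $\Delta-1$ in-leaves at its first vertex and $\Delta-1$ out-leaves at its last. Place a transitive tournament between two regular tournaments of order $2\Delta-3$, with all other edges directed forwards. The path must lie in the transitive part, so $n+2\Delta-5$ vertices are not enough. Mycroft and Naia [13] asked whether $n+2\Delta-4$ is the truth for large $n$. We do not settle this, and our constant $C$ is very large.

Theorem 1.1 contains the bound $n+O(k)$ and each of the degree results above. Its proof uses the degree result of [4], together with median orders, whose use for this problem comes from [3, 5, 9], and absorption in the sense of [14]. Section 7.1 adapts an allocation idea from [4], and Section 7.2 uses a fixed-point lemma from [12].

Section 2 gives our notation and an outline of the proof and of the paper.

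## 2 Preliminaries

### 2.1 Notation

All trees and forests are oriented and have maximum degree at most $\Delta$. We identify sets of vertices of a tournament with subtournaments, and embedded vertices with their images. We say $u$ *dominates* $v$ if $u\to v$. A *support of $x$ from $v$* is a vertex $u$ with $v\to u\to x$.

During an embedding, each vertex of the tournament is *used* (or *covered*) or *free*. The *slack* is the number of free vertices minus the number of vertices still to be embedded.

In a rooted forest, a *branch at $v$* consists of a child of $v$ and its descendants. It is an *out-branch* if $v$ dominates that child, and an *in-branch* otherwise. The *out-closure* of a set consists of the vertices reachable from it by directed paths, and the *in-closure* is defined dually. An *out-arborescence* or *in-arborescence* is a tree equal to the corresponding closure of its root. We freely use the duals of definitions and results, obtained by reversing all edges.

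A *$\rho$-random* set contains each vertex independently with probability $\rho$. We use Chernoff's bound without comment, and omit unimportant rounding. Fix constants
$$1\ll\kappa\ll K_1\ll K_2\ll K_3\ll1/\varepsilon\ll K_4\ll K_5\ll K_6\ll1/\varepsilon_1\ll\Lambda_0\ll C_0\ll\Delta,$$
each sufficiently large in terms of those before it. Assuming that $\Delta$ is large affects only the value of $C$. Put
$$a=C_0\Delta,\quad b_0=K_6a,\quad z=K_6b_0,\quad b=K_6z,\quad w=K_6b,\quad L=2K_2,\quad L'=(2K_4+1)L.$$
We will show that slack $w$ suffices for every forest. Write $\Lambda=\Lambda(N)=\max\{\Lambda_0,\log(N/a)\}$. For $N\ge a$ we have
$$N/\Lambda^{1000\kappa}\ge\max\{\sqrt{C_0}\,\Delta,\ N^{0.9}\}.\tag{1}$$

### 2.2 Proof outline

We use induction on $n$. Cutting the tree in two and applying induction twice would double the error, and we cannot even lose one vertex in each step. So, apart from one part of the tree with which we continue, induction is applied only where the unused vertices can be passed on.

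In each step we remove a subtree $Q$ of size $\Lambda^{O(1)}$. Each remaining component is either small, or large and begins with a long path carrying few other vertices. We place $Q$ in a median order, with the components attached by in-edges before it and the others after it. These form two *sides*.

If the small components of a side have linear total size, we finish that side with slack much less than $w$, using the covering and absorbing results of Section 3. Otherwise we embed all but one large component. Its parent must still reach all but $\zeta$ free vertices by suitable paths, with no increase in $\zeta$. We call this *access* (Section 4).

In-branches along a directed path force us to skip vertices. In Section 5 we cover those vertices with in-arborescences, for which we prove the better bound $b_0$ within the same induction.

Section 6 embeds a side, and Section 7 completes the induction. When both sides are large, two errors could add up. To prevent this we show that every rooted problem either needs only slack $b\ll w$, or tolerates $2w$ inaccessible vertices.

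### 2.3 Tree embedding results

A forest extends to a tree on the same vertices without exceeding our degree bound, so the following results apply to forests.

**Theorem 2.1** (El Sahili [6]). *Every tournament on $3m-2$ vertices contains every $m$-vertex tree.*

**Theorem 2.2** (Benford and Montgomery [4]). *For each $\alpha>0$ there are $c>0$ and $n_0$ such that, for $n\ge n_0$, every $(1+\alpha)n$-vertex tournament contains every $n$-vertex tree with maximum degree at most $cn$.*

**Lemma 2.3** (Thomason [15]; see [4, Section 5.1]). *Let $P$ be a non-directed path of length $\ell$, and let $X,Y$ be sets of at least $\ell+3$ vertices in a tournament. Then $X\cup Y$ contains a copy of $P$ starting in $X$ and ending in $Y$.*

To embed branches *greedily* means to apply Theorem 2.1 inside the neighbourhoods of their parents. We also use two standard facts. At most $2t+1$ vertices of a tournament have in-degree at most $t$. Every tournament has a *king*, a vertex reaching all others in at most two steps.

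All forests considered in the inductive step are smaller than the tree being embedded, which gives the following.

**(I)** *If $N\ge a$ and $|U|\le N$, then the forest $U$ embeds in any set of $|U|+\min\{w,N/\Lambda^{500\kappa}\}$ vertices.*

Indeed, slack $w$ suffices by induction. If $N/\Lambda^{500\kappa}<w$, then $N/a$ is bounded independently of $C_0$, and Theorem 2.2 applies.

### 2.4 Median orders

A *median order* of a tournament maximises the number of forward edges. Its intervals are again median orders. Property (M3) below is a robust form of [3, Lemma 2.9].

**Lemma 2.4.** *Let $v$ be a vertex of a median order.*

**(M1)** *If $x$ is $d$ places after $v$, then $v$ dominates at least half of the $d$ vertices after it, and $x$ is dominated by at least half of the $d$ vertices before it. So either $v\to x$, or $x$ has a support from $v$ between them.*

**(M2)** *For $t\in\mathbb N$, all but $4t$ of the in-neighbours $x$ of $v$ after $v$ have at least $t$ supports from $v$ between $v$ and $x$. Hence all but $6t$ vertices after $v$ have at least $t$ supports from $v$ lying after $v$.*

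**(M3)** *If $x$ is $d\ge1000$ places after $v$, then, within the interval between them, $x$ has at least $d/4$ in-neighbours which each have at least $d/30$ supports from $v$. Hence, for $3\le\ell\le d/100$, there is a directed $v$–$x$ path of length $\ell$ in this interval whose interior avoids any given $d/100$ vertices.*

*Proof.* For (M1), move $v$ or $x$ to the other end of the interval.

For (M2), let $x_1,\dots,x_s$ be the exceptional in-neighbours in order, and move each in turn to just before $v$. Apart from $v$, suppose $x_i$ passes $f$ out-neighbours and $g$ in-neighbours of $v$. By (M1), $f\ge g+i$, so the move gains at least $1+f-2(t-1)-g\ge i-2t+3$ forward edges. The total gain is at most $0$, so $s\le4t$. Also, fewer than $2t$ of the later out-neighbours of $v$ have fewer than $t$ in-neighbours among them.

For (M3), apply (M1) and (M2) to the interval, with $t=\lceil d/30\rceil$. Then take a directed path on $\ell-2$ supports of a suitable in-neighbour of $x$. ∎

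**Lemma 2.5.** *Let $c\notin W\supseteq H$, and suppose $c$ reaches each vertex of $H$ in at most $r$ steps through $W$. Let $r\le\ell<|H|-10$. Then there is a directed path $P$ of length $\ell$ from $c$ through $W$, lying in $H$ after its first $r$ steps, whose end reaches all of $H-P$ in at most $9$ steps through $H-P$.*

*Proof.* We first find a path of length at most $r$ whose end reaches the rest of $H$ in $4$ steps. Take a path $P=u_0\dots u_k$ from $c$ to a king of $H$, with $k\le r$, and let $x$ be a king of $H-P$. If no $u_i$ dominates $x$, then $u_k$ reaches $x$ through a vertex of $H-P$, as required. Otherwise cut $P$ at the last $u_i$ dominating $x$. Then $x$ dominates the discarded vertices, so $3$ steps suffice.

Next, if the end of a path reaches the rest of $H$ in $j$ steps, then a king of its remaining out-neighbours in $H$ does so in $j+1$ steps. Following such a single step by the first operation, inside $H$, extends the path by between $1$ and $6$ vertices and restores $j\le4$. Repeat this, and finish with at most $5$ single steps. ∎

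Call a path ending at $p$ *good* if it is directed towards $p$, or if its last three edges are.

**Lemma 2.6.** *Let $Q$ be a tree with at most $h$ vertices in which the path from $q$ to $p$ is good. Let $v$ lie in a median order, with the $K_1^2h$ vertices on each side of it free. Then $Q$ embeds among these vertices so that $q=v$, $p$ is not before $q$, all vertices between $q$ and $p$ are used, and the other vertices of $Q$ are at least $10^7h$ places from both. The number of vertices placed before $q$ does not depend on $v$. If $Q$ is an in-arborescence with root $p$, no vertex after $p$ is needed.*

*Proof.* Let $d=K_1h$. If the path is directed, place it on consecutive vertices.

Otherwise, put $p$ directly after $q$, and let $s$ begin the final directed segment of the path. By (M1) we can embed the part strictly between $q$ and $s$ greedily, at distance between $d$ and $3d$ from $v$. The vertex before $s$ on the path is an out-neighbour of $s$, so we can put $s$ between $10d$ and $40d$ places before $v$. Join $s$ to $p$ by (M3), avoiding the used vertices and the $d/100$ vertices before $v$.

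In both cases, embed the other components greedily at distance between $100d$ and $400d$ from $v$. They go before $v$ if attached by an in-edge, and after $v$ otherwise. ∎

## 3 Covering and absorbing

### 3.1 Covering with one forest

**Lemma 3.1.** *Let $X$ and $A$ be disjoint vertex sets and $U$ a rooted forest.*

1. *Suppose each $x\in X$ dominates at least $\eta|A|\ge10|U|$ vertices of $A$, and at least $m$ vertices of $U$ lie in in-branches. Then $U$ embeds in $X\cup A$, with its roots in $A$, covering at least $\min\{m,\eta|X|/50\}$ vertices of $X$.*
2. *If $|A|\ge20|U|$, at least $m$ vertices lie in in-branches and at least $m$ lie in out-branches, then $U$ embeds with its roots in $A$, covering at least $\min\{m,|X|/200\}$ vertices of $X$.*
3. *If $|A|\ge20|U|$, then $U$ embeds in $X\cup A$ covering at least $\min\{|U|,|X|/200\}$ vertices of $X$.*

*Proof.* (1) Let $s=\lceil\eta|X|/50\rceil$, so that $\lceil\eta|X|/2\rceil\ge6s-5$. Suppose at least $\min\{m,s\}$ vertices lie in in-branches of size at most $s$. Choose disjoint such branches with total size between $\min\{m,s\}$ and $2s-1$. At least $\eta|A|/2$ vertices of $A$ have at least $\eta|X|/2$ in-neighbours in $X$. Embed the rest of $U$ among these, and the chosen branches greedily in $X$.

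Otherwise there is a minimal in-branch $B$ with $|B|>s$, and fewer than $s$ vertices lie in in-branches inside $B$. Starting from the root of $B$, take vertices of its out-closure in $B$ one at a time, each with all its in-branches, until between $s$ and $2s-1$ vertices are taken. All edges leaving this subtree point away from it. Embed it in $X$, and the rest of $U$ greedily in $A$.

For (2) and (3), we may assume by duality that half of the vertices of $X$ each dominate half of $A$. Now (1) gives (2). It also gives (3), unless fewer than $s=\min\{|U|,\lceil|X|/200\rceil\}$ vertices lie in in-branches. In that case, take between $s$ and $2s-1$ vertices as above, starting from the roots of $U$. ∎

### 3.2 Covering with many trees

In the rest of this section, $\mathcal U$ is a family of rooted trees with $|\mathcal U|$ vertices in total. Each $U\in\mathcal U$ has a *list* $A_U$ in which its root must be embedded. It also has a *weight* $\lambda(U)$, which is at most the number of its vertices lying in out-branches. Given a set $S$, a set $R$ is *ample* if each list contains, and each vertex of $S$ dominates, at least $K_1|\mathcal U|$ vertices of $R$.

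**Lemma 3.2.** *Let $X,S,R$ be disjoint, with $R$ ample. Let $\mathcal U$ have total weight $m$, and put $\psi=\min\{1,m/|S|\}$. Suppose each $x\in X$ has at least $t$ in-neighbours in $A_U\cap S$ for trees $U$ of total weight at least $m/3$. Suppose $G\ge K_1$ and*
$$|X|\le\min\{Gt,\ m/G^{10}\},\qquad\psi t\ge G^{20}\Delta,\qquad G^3\le\lambda(U)\le\psi m/G^{20}\quad(U\in\mathcal U).$$
*Then some of the trees can be embedded in $X\cup S\cup R$ so as to cover a quarter of $X$.*

*Proof.* Put $x_0=|X|/2$ and $\xi=100x_0/m$. We embed trees one at a time, each covering at least $\xi\lambda(U)$ vertices, until $x_0/2$ are covered. Until then, the embedded trees have weight at most $m/200$.

If half of $X$ has fewer than $10|\mathcal U|$ out-neighbours in $R$, apply the dual of Lemma 3.1(1) to that half, with $A\subseteq A_U\cap R$. Otherwise, replace $X$ by $x_0$ vertices with at least $10|\mathcal U|$ out-neighbours in $R$. Any tree with at least $\xi\lambda(U)$ vertices in in-branches can be embedded by Lemma 3.1(2), so suppose none remains. Then each root has at least $\lambda(U)/2$ descendants in its out-closure.

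Call a vertex of $X$ *live* if it is uncovered and had at least $t/2$ free in-neighbours in $S$ before the current tree was begun. The *cost* of using a vertex of $S$ is its current number of live out-neighbours. We keep the total cost below $tx_0/100$, so at most $x_0/50$ uncovered vertices are not live. Call a free vertex of $S$ *usable* if it has $t/100$ free in-neighbours in $S$. At most $t/50+1$ are not.

By averaging, some unembedded $U$ has a set of $tx_0/10$ edges from usable vertices of $A_U$ to live vertices, with at most $t$ entering each vertex. Put
$$\lambda=\lambda(U),\qquad h=\lceil10^4x_0/t\rceil\le G^2,\qquad y=\max\{h,\lceil h\xi\lambda\rceil\},\qquad\lambda^*=\psi t/G^5.$$
The hypotheses give $\lambda^*\ge\max\{y,10h\Delta\}$, and either $y=1$ or $y\le x_0/1000$.

We embed an out-arborescence containing the root on usable and live vertices, covering at least $h\xi\lambda$ live ones. Its in-branches then go greedily into $S$, at a cost of at most $x_0/h$ per covered vertex. Its remaining out-branches go into $R$.

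Below, descendants are counted within the out-closure of the root. To *plant* a vertex with $n'\ge h$ descendants, put it on an available vertex of $S$ with the largest number $d$ of live out-neighbours, and embed $\min\{n',\lceil d/3\rceil,y\}$ of its descendants, connected to it, among these. This costs at most $\max\{3,x_0/h\}$ per covered vertex. We will always have $d\ge tx_0/(100|S|)$. So if $n'\le\lambda^*$, planting covers at least $\min\{y,10h\xi n'\}$ vertices.

- If the root has at most $\lambda^*$ descendants, plant it.
- If a child has more than $\lambda^*$ descendants, embed a $y$-vertex out-arborescence rooted at that child among the heads of our edges, of which there are at least $x_0/10$. Then embed the root, at cost at most $x_0\le yx_0/h$.
- Otherwise, the children with at least $h$ descendants have at least $\lambda/4$ descendants in total. Call a tail of our edges a candidate if its out-neighbours are the tails of a quarter of the edges. Non-candidates are the tails of at most half of the edges plus $x_0$, so candidates are the tails of more than $2x_0$ edges. Hence two candidates have live out-degrees within a factor $2$. Put the root on the one dominating the other, and plant the children until $h\xi\lambda$ vertices are covered. The root costs at most twice as much as the first child.

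As $x_0/h\le t/10^4$, the total cost is at most $4tx_0/10^4$. ∎

**Remark.** Suppose all the trees have at most $10\Delta$ vertices, and $S$ is divided into blocks of size at most $t/10^4$. Then we can ensure that at most one vertex in each block, and none in one specified block, needs out-neighbours in $R$. Indeed, only the first case above occurs. Ignore the specified block, maximise $d$ over all unembedded trees, and embed $\min\{n',\lceil d/3\rceil\}$ descendants. If the root still has an unembedded out-branch, declare its block unusable. This loses at most $3t/10^4$ further relevant edges per covered vertex.

For $a\le s\le N$, put $j(s)=1+\log_2\min\{s/a,N/s\}$. We use the following condition on sets $V$ and $S$.

**(P)** *For each list $A$ and each $s\in[t_0,N]$, all but $s/10$ vertices of $V-A$ have at least $\rho s/j(s)^2$ in-neighbours in $A\cap S$.*

**Lemma 3.3.** *Let $1/\Lambda_0\ll\alpha\ll\nu\ll\rho\ll1/K_6$ and $a\le t_0\le N$. Let $V$ and $S$ have size at most $N$ and satisfy* (P)*. Let $R$ be ample and disjoint from $V\cup S$. Let $\mathcal U$ have total weight $m\ge\rho N$, with all weights in $[\Lambda^{\kappa/2},m/\Lambda^{\kappa/2}]$.*

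*Then there are $Z\subseteq V$ and $S'\subseteq S-Z$, with $|Z|\le t_0$ and $|S'|\le2\nu N$, such that the following holds. For each $Y\subseteq V-Z$ with $|Y|\le\alpha N$, some of the trees embed in $Y\cup S'\cup R$ covering all but $K_1a$ vertices of $Y\cup(S'\cap V)$.*

*If all the trees have at most $10\Delta$ vertices, we may exempt a set $\{u_1,u_2,\dots\}$ from dominating any of $R$, provided we can use a further set $R'$, disjoint from $V\cup S\cup R$, in which each $u_i$ with $i\ge\Delta$ dominates $\rho i$ vertices $u_l$ with $i/2\le l\le i$.*

*Proof.* We peel layers from $V$ until a set $Z$ of at most $t_0$ vertices remains. Suppose $X$ remains, and put $s=|X|$, $j=j(s)$ and $\tau=\rho/j^2$.

If the weighted average of $|X\cap A_U|$ is at least $\tau s/10$, then at least $\tau s/20$ vertices of $X$ lie in lists of total weight at least $\tau m/20$. These form a *direct* layer. Otherwise, lists of weight at least $0.8m$ have $|X\cap A_U|\le\tau s/2$. By (P), at least $s/3$ vertices of $X$ then have $\tau s/2$ in-neighbours in $A_U\cap S-X$ for trees of weight at least $m/2$. These form an *indirect* layer. There are $O(j^2/\rho)$ layers for each dyadic range of $s$.

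For each layer and each round $i\le10\log(s/\rho a)$, put $\sigma=\rho^2/(ij)^4$. These numbers sum to at most $1$. Assign each tree to this round with probability $\sigma$, and each vertex of $S-Z$ with probability $\nu\sigma$. Let $S'$ be the set of assigned vertices.

With positive probability, $|S'|\le2\nu N$, each $|S'\cap X|\le2\nu s$, and each round has weight $(1\pm0.1)\sigma m$. Moreover, all but $a$ vertices then keep the property defining their layer in each of its rounds. For a direct layer this holds with a $\tau/30$ fraction of the round's weight. For an indirect layer it holds with a third of that weight and $t=\nu\sigma\tau s/4$ in-neighbours. Indeed, a given vertex fails with probability at most $e^{-\Lambda^2}+e^{-\sqrt s}$. We ignore the failing vertices.

Cover the layers in reverse order, so that the assigned vertices outside $X$ are still free when needed. In a given layer we must cover $x\le\min\{s,2\nu s+\alpha N\}$ vertices. Each round will cover a quarter of those remaining. Put
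$$G=(ij/\rho)^{10}\max\{1,x/\nu s\}\le\Lambda^{30},$$
so that $x\le Gt$. We check the other hypotheses of Lemma 3.2 for round $i$.

- The bounds on the weights hold as $\kappa$ is large.
- We have $\psi t\ge G^{20}\Delta$, because $s/\Delta=C_0s/a$, while the other factors are polynomial in $1/\nu$ and $\log(2s/a)$.
- We have $G^{10}(3/4)^{i-1}x\le0.9\sigma m$, because $s\le2^{1-j}N$. If $s\ge\alpha N/\nu$, use $x\le3\nu s$ and $\nu\ll\rho$. Otherwise use $\alpha\ll\nu$.

So Lemma 3.2 performs each round of an indirect layer. In a direct layer, some unused list contains a $1/G$ fraction of the uncovered vertices, and Lemma 3.1(3) covers at least a $G^2\lambda(U)/\sigma m$ fraction of them. A quarter are therefore covered before a $1/G^2$ fraction of the weight is used.

At most $\rho a^2/s$ vertices remain in each layer, and these sum to less than $K_1a/2$.

For the last assertion use the Remark, with blocks of $t/10^4$ consecutive $u_i$ and the first block specified. The sum of $1/t$ over all rounds is $O_\nu(1/a)$. So $u_1,\dots,u_{2i}$ need only $O_\nu(i\Delta/a)\le\rho i/4$ out-neighbours in total, and these can be found greedily in $R'$. ∎

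### 3.3 Absorbing

A *parcel* is a family of trees with a common list and total size between $N/\Lambda^{201\kappa}$ and $2N/\Lambda^{\kappa-1}$.

**Lemma 3.4.** *Let $1/\Lambda_0\ll\alpha\ll\gamma\ll1/K_6$ and $a\le t_0\le\max\{K_1a,\alpha N\}$. Let $|V|\le N$ and $E\subseteq V$, and let $W_1,W_2,S\subseteq V$ be disjoint. Let $\mathcal U$ consist of at most $\Delta\Lambda^{200\kappa}$ trees of size at most $N/\Lambda^{\kappa-1}$, with at most $\Lambda^{200\kappa}$ different lists. Suppose $|\mathcal U|\le N$, at least $\gamma N$ vertices of $\mathcal U$ lie in out-branches, and:*

- *each list has $\gamma N$ vertices in each of $W_1$ and $W_2$, and each vertex of $S$ dominates $\gamma N$ vertices of $W_2$;*
- (P) *holds for $V-E$ and $S$ with $\rho=\gamma$;*
- *for each list $A$, all but $\gamma^2N/10$ vertices of $E$ have $\gamma^4N$ in-neighbours in $A\cap W_2$.*

*Then there are $\mathcal A\subseteq\mathcal U$ and disjoint sets $R\subseteq W_1\cup W_2\cup S$, $Z\subseteq V-E$ and $Z'\subseteq E$, with*
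$$|R|\le|\mathcal A|+K_2a-\alpha N,\qquad|Z|\le t_0,\qquad|Z'|\le\gamma^2N,$$
*such that $\mathcal A$ embeds in every subset of $V-Z-Z'$ which contains $R$ and has $|\mathcal A|+K_2a$ vertices. No vertex of $Z'$ has $\gamma^4N$ in-neighbours in every $A\cap W_2$.*

*Proof.* If $\alpha N\le K_2a$, take everything to be empty. Otherwise choose $\alpha\ll\nu\ll\rho\ll\rho_2\ll\rho_1\ll\delta\ll\gamma$. Let $\lambda(U)$ be the number of vertices in out-branches, and discard the trees with $\lambda(U)<\max\{\gamma|U|/4,\Lambda^\kappa\}$. By (1), weight at least $\gamma N/2$ remains. All but a negligible part of it can be divided into parcels.

*Step 1: the last trees to be embedded.* Let $J=10w/a$. At least $\gamma N/2$ vertices of $W_1$ lie in the lists of a $\gamma/2$ fraction of the trees, counted by size. By convexity, a set $F$ of $\Omega_{\gamma}(N)$ of these lies in the lists of some $J+1$ parcels. Set one of these parcels aside.

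If $N/\Lambda^{500\kappa}>a$, do the following for each of the other $J$. Remove from it an *absorber* with between $a/10$ and $a/3$ vertices, consisting either of whole trees or of branches of one direction at one vertex. (Consider a deepest vertex with at least $a/5$ descendants, if there is one.) Embed the rest of the parcel among the vertices of $F$ with in- and out-degree at least $|F|/10$ in $F$. Replace $F$ by its free vertices, intersected with the appropriate neighbourhood of the absorber's parent if it has one. The absorbers can now be embedded anywhere in $F$, and together they have at least $w$ vertices.

*Step 2: a robust matching.* We find a family $\mathcal I$ of other trees and a set $F_1\subseteq F$, of size at least $\delta N$ and equal in size up to one tree, with these properties:

- each list contains a $\gamma/5$ fraction of $F_1$, and each vertex of $F_1$ lies in the lists of a $\gamma/5$ fraction of $\mathcal I$;
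- any $\gamma/50$ fraction of $\mathcal I$ and any $\gamma/50$ fraction of $F_1$ have an incidence.

Start with a pair of equal size and incidence density at least $0.49\gamma$. Suppose two subsets of relative size $\gamma/100$ have less than half the current density. Extend them to equal partitions, and pass to a pair of parts whose density is larger by a factor $1+\gamma^2/10^5$. This happens a bounded number of times. Finally, delete the few members of low degree.

*Step 3: the reserve.* Let $V$ now exclude the used vertices. Let $D_1\supseteq F_1$ consist of the vertices lying in the lists of a $\delta$ fraction of the weight of $\mathcal I$. All but a $\sqrt\delta$ fraction of the weight has $|A_U\cap V-D_1|\le\sqrt\delta N$. Let $D_2$ consist of the other vertices having $\gamma^5N$ in-neighbours in $A_U\cap D_1\cap(S\cup W_2)$ for half of the weight. By the hypotheses, with $s=\gamma^2N$ in (P), the set $V_0=V-D_1-D_2$ has size at most $\gamma^2N$. Put $Z'=V_0\cap E$.

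Let $R_2$ be a $\rho_2$-random subset of $W_2-V_0$. Apply Lemma 3.3 to $V_0-E$, $S$, $R_2$ and a subfamily of $\mathcal I$ of weight just over $\rho N$, obtaining $Z$ and $S'$. Let $R_1$ be a $\rho_1$-random subset of $D_1\cap(S\cup W_2)-R_2-S'$.

Let $\mathcal A$ consist of $\mathcal I$ and the parcels treated or set aside in Step 1. Let $R$ consist of the vertices used in Step 1, the sets $R_1,R_2,S'$, and a set $R_0\subseteq F_1$ chosen so that $|R|=|\mathcal A|+K_2a-\alpha N$. Then $R_0$ omits at most $2\rho_1N$ vertices of $F_1$.

*Step 4: the embedding.* Add any $\alpha N$ vertices of $V-Z-Z'$ to $R$. We cover the resulting set outside $R_0$ in three stages.

First cover its part in $V_0$ by Lemma 3.3. Next cover its part in $D_2$, of size at most $2\rho_2N$, by the dual of Lemma 3.1(1) with $A\subseteq R_1$. Then cover its part in $D_1-R_0$, of size at most $2\rho_1N$, by Lemma 3.1(3) with $A\subseteq R_0$.

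In each of the last two stages we stop when $a$ vertices remain. Averaging always provides a tree of $\mathcal I$ which covers $\lambda(U)$ vertices or an $\Omega_\delta(1)$ fraction of those remaining. The trees used thus have total size $O_\delta(\rho_2N)$ and $O_\delta(\rho_1N)$ respectively, so there is always room.

The slack within $R_0$ is now at least $2a$. Give each list of $\mathcal I$ as many slots as its remaining trees have vertices, plus $N/\Lambda^{500\kappa}$. The extra slots are fewer than the vertices of the parcel set aside. By Step 2, Hall's condition holds between the slots and the free part of $R_0$. So the rest of $\mathcal I$ embeds by (I).

The parcel set aside then embeds by (I), since there are either $w$ or $N/\Lambda^{500\kappa}$ spare vertices. Finally, embed the absorbers greedily. ∎

## 4 The inductive statements

### 4.1 Access

**Definition 4.1.** Let $c\notin F$ and $K\ge K_1$. Let $F^*$ be the set of vertices with at least $|F|/K$ out-neighbours in $F$. A *route* is a directed path from $c$ into $F$ of length at most $K$, with its interior in $F^*$. We say $c$ has *$(\zeta,K)$-access* to $F$ if:

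**(A1)** all but $\zeta$ vertices of $F$ are ends of routes on which each vertex other than $c$ has at least $\zeta/K_3$ in-neighbours in $F^*$;

**(A2)** for each $D\subseteq F$, all but $2\zeta+K|D|$ vertices of $F$ are ends of routes avoiding $D$.

This property weakens as $K$ grows. We write *$\zeta$-access* when $K=K_2$. In an order, the used set is *sparse after $p$* if, for each $i$, at most $i/10^6$ of the $i$ vertices following $p$ are used.

**Lemma 4.2.** *Let $K_1\le K\le\sqrt{K_2}$, and let $\zeta\ge a$.*

1. *If* (A2) *holds with $0.999\zeta$ in place of $2\zeta$, for some constant at most $K_2$, then* (A1) *holds too.*
2. *If $c$ has $(0,K)$-access to $F$ and $|J|\le0.999\zeta$, then $c$ has $(\zeta,K^2)$-access to $F\cup J$.*
3. *If the used set is sparse after $p$ in a median order, then $p$ has $(0,K_1)$-access to the free vertices of any interval starting directly after $p$.*

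*Proof.* For (1), we may assume $|F|>\zeta$. Then at most $3\zeta/K_3$ vertices have fewer than $\zeta/K_3$ in-neighbours in $F^*$, and we take these as $D$.

For (2), we may assume $|F|\ge\zeta/1000$. Then routes remain routes, and (1) applies.

For (3), use (M1) for the first $1000$ vertices. For the others use (M3), avoiding $D$, the used set and the last thousandth of the interval. This fails only within distance $1000|D|$ of $p$. ∎

**Lemma 4.3.** *Take a median order on $N$ vertices. Let $\log^3N\le k\le N/10$ and $\zeta\le k/100$, and suppose at most $k/10^6$ vertices are used. Suppose $p$ is among the first $k$ vertices and has $(\zeta,K)$-access to the set $H$ of free vertices among them. Let $R$ consist of $H$ and each later free vertex with probability $\pi(i)=\rho+k/20i$, where $i$ is its position.*

*With high probability, $p$ has $(\zeta,K^5)$-access to every free set $F\supseteq R$, provided that either $\rho=1/20$, or $k\log(N/k)\le\rho N\le N/20$ and $|F-R|\le K_1k$.*

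*Proof.* We have $|F|\le2K_1\rho N$. By (M1), every vertex of $F$ outside the last $N/10^4$ positions therefore lies in $F^*$.

Let $x$ have position $d>k$, and let $v$ have position at most $d/2$. By (M3), $x$ has $\pi(d)d/10$ in-neighbours in $R\cap F^*$, each with $\pi(d)d/100$ supports from $v$ in $R\cap F^*$. All of these can be taken at positions in $[d/10^4,d]$. So $v$ reaches $x$ in three steps avoiding $D$, unless $D$ has $\pi(d)d/100$ vertices in that range. Also, $F$ has at most $100K_1\pi(d)d$ vertices in $(d,2d]$. Summing over dyadic ranges, at most $K_1^2|D|$ vertices $x$ fail.

If $|D|<k/10K$, some $v$ among the first $k/2$ vertices is the end of a route in $H$ avoiding $D$. Otherwise take $v=p$, and count the first $2k$ vertices as exceptions. This proves (A2).

For (A1), choose $v$ by (A1) in $H$. Every vertex at a position beyond $k/10^4$ has at least $k/10^5$ in-neighbours in $F^*$, so there are no exceptions outside $H$. ∎

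### 4.2 Ports and tree decomposition

Consider a path $u_0\to u_1\to\cdots$ directed away from the root of a tree. The *load* $\mu_i$ is the number of vertices in the in-branches at $u_i$ which have a directed path to $u_i$. These vertices form in-arborescences attached to $u_i$. Call $u_i$ *calm* if
$$K_4(\mu_{i+1}+\dots+\mu_{i+L})\le\mu_{i+1}+\dots+\mu_{i+L'}+z.$$
Suppose $u_i$ is not calm, and the next $L$ vertices have load $\mu$. Then $\mu>z/K_4$, and one of the following $2K_4$ blocks of $L$ vertices has load less than $\mu/2$. So, if the path is long enough,
$$\text{there is a calm vertex within }L'\big(1+\log_2(1+K_4\mu/z)\big)\text{ steps of }u_i.\tag{2}$$

An *instance* is a tree $T$ rooted at a leaf $c$, with $n$ other vertices, together with a *port*. With $\Lambda=\Lambda(n)$, the port is a path from $c$ of length at most $\Lambda^{2\kappa}$ and *mass* at most $n/\Lambda^{5\kappa}$. Its mass is the number of vertices that are not descendants of its last vertex. The port must be of one of three kinds:

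- *forward*: directed away from $c$, of length $L'+1$, with $c$ calm;
- *backward*: the dual of this;
- *bent*: with at least $40$ changes of direction.

The *stem* of a forward or backward port consists of its first $L$ edges. The stem of a bent port is any initial subpath with at least $30$ changes of direction, so we may choose the direction of its last edge. The last vertex of the stem is called $r$.

An embedded root $c$ is *$\zeta$-ready* for a free set $F$ if it has $\zeta$-access to $F$ when the port is forward, and the dual property when it is backward. For a bent port, we require $|F|/200$ neighbours in $F$ in the direction of the first edge.

**Lemma 4.4.** *Let $c$ be $\zeta$-ready for $F$, where $|F|=N\ge n$. Let $\rho\ge\Lambda^{-2\kappa}/20$ and $\rho N\ge K_3\max\{a,\zeta\}$. Let $I$ be an interval of at least $10\rho N$ vertices in a median order of $F$, initial if the port is forward and final if it is backward. Let $D$ be a set of at most $\rho^2N/K_3$ vertices to be avoided.*

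*Then we can embed an initial part of the stem on vertices of in- and out-degree at least $\rho N/K_3$, so that a $\rho$-random $W\subseteq I$ has the following property with high probability. For each $x\in I$ at least $\rho N$ places from both ends of $I$, the stem, or the stem without $r$, can be completed so as to end at $x$, through vertices of $W$ with $\rho^2N/K_2$ in- and out-neighbours in $W$.*

*Proof.* For a forward port, (A2) gives a route to one of the first $\rho N/2$ vertices which avoids $D$ and the vertices of small degree. Complete it using the sets from (M3), intersected with $W$, avoiding $\rho N/1000$ vertices at each end of $I$. Backward ports are dual.

For a bent port, apply Lemma 2.3 between neighbourhoods, first to join $c$ to a vertex in the middle of $I$, and then inside $W$. ∎

The mass of the port is much less than $\rho^2N/K_3$, so the branches along the stem can then be embedded greedily.

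**Decomposition at scale $N$.** Given a rooted forest with at most $N$ vertices, let its *core* consist of the vertices whose subtrees have at least $N/\Lambda^\kappa$ vertices. The core splits into at most $2\Lambda^\kappa$ paths along which it does not branch.

Consider such a path with more than $\Lambda^{9\kappa}$ vertices outside any given port. Among the first $\Lambda^{9\kappa}$ of these is a subpath with $\Lambda^\kappa$ vertices which, with its side branches, has at most $N/\Lambda^{8\kappa}$ vertices. If this subpath changes direction $100$ times, cut at the fiftieth change. Otherwise it contains a directed path on $\Lambda^\kappa/101$ vertices. By (2), we can cut at a vertex of it which starts a forward or backward port and is preceded by three of its edges.

Let $Q$ consist of the core vertices not below a cut. Then $|Q|\le\Lambda^{11\kappa}$. Each remaining component is either *small*, with fewer than $N/\Lambda^\kappa$ vertices, or *large*. A large component forms an instance together with its parent.

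### 4.3 Sides

A *side* at scale $N\ge b_0$ consists of at most $\Lambda^{200\kappa}$ vertices, called *marks*, and a family of out-branches at them. The list of such a tree is the out-neighbourhood of its mark. Each tree is either small, with at most $N/\Lambda^{\kappa-1}$ vertices, or large, with at least $N/\Lambda^{\kappa+1}$ vertices and a forward port of mass at most $N/\Lambda^{7\kappa}$. We require that the in-branches at the roots of the small trees have at most $\sqrt{\varepsilon_1}N$ vertices in total. These bounds leave room to change the scale of a decomposition by a constant factor.

We assign the side *type A* if its small trees have at most $2\varepsilon N$ vertices, or *type B* if they have at least $\varepsilon N/2$. A side of type B is *deep* if $\Delta\le\exp(\Lambda^{1/5})$, which implies $\Lambda>\Lambda_0^{10}$. Put $k_0=a\exp(\Lambda^{1/10})$.

Suppose the side has type B and $\Lambda>\Lambda_0^{10}$. Call a small tree *straight* if the in-branches at its root form at most a quarter of it. Fix $\Lambda$ disjoint parcels of straight trees. Call a parcel *pure* if at most $k_0\Lambda^2$ of its vertices lie in in-branches inside the out-branches at its roots.

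If one of these parcels is pure, fix it. Its *heavy path* starts at its mark and always moves to the out-neighbouring child with the largest out-closure. A vertex of this path is a *hub* if that out-closure is less than an $\exp(-\Lambda^{1/5})$ fraction of the total over its out-neighbouring children. A deep side has no hubs.

The *starting point* is the first calm vertex at least three steps along the heavy path. If a hub occurs before it, or within $L'$ steps after it, we take the first hub instead. By (2), the starting point is reached in $O(\Lambda^{1/10})$ steps.

The *window size* $k$ and the *anchor* of a side are as follows.

| Side | $k$ | Anchor |
|---|---|---|
| Type A | $N/\Lambda^{\kappa+2}$ | the mark of a chosen large tree, if there is one |
| Type B, deep | $k_0$ | the starting point, if there is a pure parcel |
| Type B, not deep | $a$ | none |

When a starting point is used, we first add the heavy path up to it to the marks. The in-branches along that part are removed from the side and embedded separately.

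The side is *$\zeta$-anchored* in a median order on $N$ vertices if $\zeta\le k/100$, the marks are among the first $k$ vertices, at most $k/10^6$ vertices are used, and any anchor has $(\zeta,K_1^{10})$-access to the free vertices among the first $k$.

Further unembedded branches are *light* if they have at most $10\varepsilon N$ vertices and, with probability at least $0.9$, can be embedded avoiding both the first $k$ vertices and a $\frac12$-random set. They count towards the vertices still to be embedded.

**Proposition 4.5.** *Consider a $\zeta$-anchored side with some light branches.*

**(A)** *If it has type A and non-negative slack, we can embed everything except the chosen large tree, so that the anchor has $(\zeta,K_1^{50})$-access to the set of all remaining free vertices.*

**(B)** *If it has type B, $\zeta\in\{0,z\}$ and the slack is at least $b/2$, we can embed everything. If the trees of the side are out-arborescences and $\zeta\in\{0,a\}$, slack $b_0/2$ suffices.*

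**(B′)** *If it has type B and is not deep, slack $b_0/2$ also suffices when anchoring is replaced by the following condition. Each mark dominates $N/5$ free vertices and, for each $t\ge a$, all but $30t$ free vertices have $t$ free supports from it, each with $N/200$ free out-neighbours.*

An instance is *cheap* if it can be embedded whenever $c$ is $z$-ready for $F$ and $|F|\ge n+b$. It is *absorbing* if it can be embedded whenever $c$ is $2w$-ready for $F$ and $|F|=n+w$.

**Theorem 4.6.**

1. *Every $n$-vertex forest embeds in every tournament on $n+w$ vertices.*
2. *Every instance is cheap or absorbing.*
3. *An instance which is an out-arborescence can be embedded whenever $c$ has $a$-access to $F$ and $|F|\ge n+b_0$.*

Part (1) gives Theorem 1.1. We prove Proposition 4.5 and Theorem 4.6 together, by induction on the number of vertices to be embedded. Theorem 4.6 for $n$ vertices uses both statements for fewer vertices. Proposition 4.5 for $n$ vertices uses Theorem 4.6 for at most $n$ vertices, and itself for fewer.

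In particular, Proposition 4.5, Lemma 4.2 and Theorem 4.6(3) give the following for smaller forests.

**(II)** *A $0$-anchored side of out-arborescences, with light branches, can be embedded if its slack is at least $b_0$.*

## 5 Embedding along directed paths

In this section $F^*$ is defined with $K=K_2$.

### 5.1 One step

**Lemma 5.1.** *Let $c$ have $\zeta$-access to $F$, where $\zeta\ge a$, and fix a median order of $H\subseteq F$. Let $c=u_0\to\dots\to u_{L'}$ be a path with $c$ calm. Let $Q$ be a tree meeting it in $u_L,\dots,u_{L'}$, and let $p\in Q$ be such that every path of $Q$ ending at $p$ is good. Attach in-arborescences of total size $\mu$ to $Q$ and to $u_1,\dots,u_{L-1}$.*

*Let $m\ge1.001\zeta$ and $|Q|\le\Lambda(m)^{150\kappa}$. If $\mu>0$, suppose $\zeta\ge z$ and $m\ge\mu+b_0$. Suppose either $|H|\ge2m$, or $Q$ is a directed path ending at $p$ and $|H|\ge m+a+L+|Q|$. Put $\theta=m/10K_3$ and $h=\Lambda(m)^{200\kappa}$.*

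*Then everything can be embedded, except for some postponed in-arborescences of total size at most $\theta/K_3$, so that:*

1. *at most $m-\mu+a$ free vertices of $H$ precede $p$, and $Q$ lies within $2K_1^2h$ places of $p$;*
2. *each used vertex lies in $F^*$ or among the first $2m$ vertices of $H$, and at most $L$ used vertices outside $Q$ come after $p$;*
3. *each postponed tree has a list of $\theta/10$ free in-neighbours of its parent in $F^*$, none before $p$;*
4. *the used set is sparse after $p$, however the postponed trees are embedded inside their lists.*

*If $p$ is not specified, the conclusion holds for some embedded vertex $p$. It also holds without $u_0,\dots,u_{L-1}$, and then $\zeta$ plays no role.*

*Proof.* Decompose the in-arborescences attached to $Q$ at scale $m$. This extends $Q$ to a tree $Q'$ with at most $h$ vertices, carrying a dual side. Let $q$ be its anchor. If only one of $p,q$ is specified, take them equal, and if neither is, take both to be any one vertex.

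We find a route whose vertices each have $\theta$ in-neighbours in $F^*$. If $m\le10\zeta$, (A1) gives one ending among the first $\zeta+1$ vertices of $H$. Otherwise (A2) gives one ending among the first $m/2$, which avoids the vertices within $2\theta$ places of position $m$. Embed the start of the path along this route.

As $c$ is calm, $u_1,\dots,u_L$ have load at most $2m/K_4\le\theta/K_3$. Postpone the in-arborescences at a route vertex if fewer than $\theta/2$ of its in-neighbours lie among the first $m$ vertices of $H$.

Embed $Q'$ by Lemma 2.6. Choose the position of $q$ so that, once the path is completed, the slack before $q$ for the non-postponed trees is between $m-\mu$ and $m-\mu+a$. If $m>10\zeta$, take slack $m-\mu$, and then the route is far from $q$. If $m\le10\zeta$, then $h$ is bounded in all our applications with $\zeta\le6w$, and the available range lets us keep the route $2K_1^2h$ places from $q$. (In the one application with larger $\zeta$, we have $m>10\zeta$.)

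Join the route to $u_L$ by (M3), avoiding the first $4\theta$ vertices and those within $\theta$ places of $q$. By Lemma 4.2(3), the dual side is $0$-anchored in the initial segment ending at the last vertex of $Q'$, where the vertices from $q$ onwards are regarded as used. The non-postponed trees at $u_1,\dots,u_{L-1}$ have lists of size at least $\theta/3$ there, so they are light. Now apply (II).

Choose the lists in (3) to avoid the $\theta/10$ vertices after $p$. This gives (4). ∎

Call $p$ a *robust king* of $H$ if, for each $s\ge K_1\zeta$, all but $s/10$ in-neighbours of $p$ in $H$ have at least $s/10^4$ supports from $p$ in $H$.

**Lemma 5.2.** *Let $\zeta\in\{a,z,2w\}$, let $c$ have $\zeta$-access to $F$, and fix a median order of $H\subseteq F$. Let $c=u_0\to\dots\to u_\ell=p$ be a path with $\ell\ge L'$, where $c$ is calm and no $u_i$ with $L'\le i\le\ell-L'$ is calm. Let $u_1,\dots,u_\ell$ have total load $\mu$, with $\mu=0$ if $\zeta=a$. Suppose $|H|\ge\mu+\ell+10\zeta$.*

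*Then the path and its in-arborescences can be embedded, using only $F^*$ and the first $2(\mu+2\zeta)$ vertices of $H$, with $u_L,\dots,u_\ell$ and their in-arborescences in $H$, so that:*

1. *$p$ has $(\zeta,K_1^2)$-access to the free part of each initial segment of $H$ of length at least $\mu+\ell+10\zeta$;*
2. *with high probability, $p$ is a robust king of every free subset of $H$ containing a $\frac1{20}$-random set of the free vertices.*

*The in-arborescences can also be made to avoid a $\frac12$-random subset of $F-H$.*

*Proof.* By (2), $\ell\le L'(3+\log_2(1+K_4\mu/z))$.

If $\mu>\zeta/100$, apply Lemma 5.1 with $m=\max\{\mu+b_0,1.001\zeta\}$. At most $0.999\zeta$ free vertices precede $p$, so (1) follows from Lemma 4.2.

Suppose $\mu\le\zeta/100$, so that $\ell$ is bounded. Let $H_0$ consist of the $K_1\ell$ vertices after the first $\zeta$. By (A1), $c$ reaches one of the first $\zeta+1$ vertices of $H$. By (M1) or (M3), it then reaches all of $H_0$ within $K_2+3$ steps, through vertices with $\zeta/K_3$ in-neighbours in $F^*$. Embed the path by Lemma 2.5.

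Postpone the in-arborescences at $u_1,\dots,u_{L-1}$, which have at most $2\zeta/K_4$ vertices. Give them lists of size $\zeta/3K_3$ avoiding the $\zeta/2K_3$ vertices after position $\zeta$. Embed the other in-arborescences greedily among the first $\zeta$ vertices, avoiding these lists.

However the postponed trees are embedded, $p$ reaches all free vertices of $H_0$ in $9$ steps. From one of the first $\ell+1$ of these it reaches every later free vertex by (M3). In the initial segment considered, each vertex after position $\zeta$ has $\zeta/4$ free in-neighbours of large out-degree. This gives (A1). Applying (M3) from $p$ itself gives (A2), with at most $\zeta+2|H_0|+1000|D|$ exceptions.

In both cases, embed the postponed trees outside a $\frac12$-random set. At most $2\zeta$ free vertices precede $p$, and at most $a$ other vertices after $p$ are used. So (2) follows from (M2) with $t=s/100$. ∎

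### 5.2 Repeated steps

**Lemma 5.3.** *Let $T$ be an instance with $c$ being $\zeta$-ready for $F$, or a tree with no port. Here $\zeta\in\{z,2w\}$, or $\zeta=a$ and $T$ is an out-arborescence instance. Let $Q$ be a subtree meeting any port in its part from $r$ onwards, and let $p\in Q$ lie beyond the port. If the port is bent, let $r$ dominate its predecessor. Let $Q^*$ be the in-closure of $Q$, without $c$.*

*If $H\subseteq F^*$ and $|H|\ge K_6(|Q^*|+\zeta)$, then $Q^*$ can be embedded in $F^*$, with $Q$ in $H$, so that $p$ has $(\zeta,K_1^{10})$-access to the free part of $H$ and is a robust king of it. All but $L$ vertices avoid a $\frac12$-random subset of $F-H$.*

*Proof.* Put $k=|H|/K_3$. Suppose first that the path from $c$ to $p$ is directed away from $c$. Apply Lemma 5.2 repeatedly. Each step goes to the first calm vertex at least $L'$ steps ahead, or to $p$ if that vertex would be beyond $p$ or within $L'$ of it. After the first step, both sets in Lemma 5.2 are taken to be the free part of $H$.

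This embeds the in-closure of $p$. The rest of $Q^*$ is attached by out-edges to vertices with at least $|H|/2K_2$ out-neighbours in $H$. Embed it greedily in $H$, avoiding the set $R$ from Lemma 4.3 for the last order, with $\rho=1/20$.

Otherwise, embed the in-closure of $p$ by the last form of Lemma 5.1, with $Q=\{p\}$ and $m=\mu+b_0$. Then Lemma 4.2 and (M2) give both conclusions of Lemma 5.2, and we embed the rest of $Q^*$ as before.

If the port is forward in this second case, $r$ is not in the in-closure of $p$, and we must also join $c$ to it. Before choosing $R$, use (A2) to reach one of the first $10K_2k$ vertices of $H$. In doing so, avoid the first $k$, and those with fewer than $3k$ in-neighbours in $F^*$. Place $r$ after position $20K_2k$, and complete the stem by (M3), avoiding the same vertices and $R$. Embed its in-arborescences greedily outside $R$. ∎

**Lemma 5.4.** *Consider a side of type B with $\Lambda>\Lambda_0^{10}$ and embedded marks. Let $\zeta=z$, or let $\zeta=a$ if its trees are out-arborescences. Let $H,R$ be disjoint free sets with $|H|\le k_0\Lambda^2$ and $|R|\le N$.*

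*Suppose each mark and each vertex of $H$ dominates $10^{-5}N$ vertices of $R$. Suppose that, for each mark, all but $10^{-6}N$ vertices of $R$ have $10^{-10}N$ supports from it in $R$. If there is a pure parcel, suppose its starting point is a mark which has $(\zeta,K_1^{100})$-access to $H$ and, if it is a hub, is a robust king of $H$.*

*Then the fixed parcels can be embedded in $H\cup R$ covering all but $K_5\zeta$ vertices of $H$.*

*Proof.* Throughout, $H$ denotes its uncovered part.

Suppose no parcel is pure. For each tree, averaging gives a vertex $u\in R$ in its list, of linear in-degree in $R$, such that a constant fraction of $H$ dominates a constant fraction of the linear-size set $N^+(u)\cap R$. Put the root on $u$, embed its in-branches in $R$, and apply Lemma 3.1(1) to its out-branches. Each parcel covers a constant fraction of $H$, so $\Lambda$ parcels suffice.

Otherwise we follow the heavy path in steps, until $|H|\le K_5\zeta$. Each step goes to the first calm vertex at least $L'$ steps ahead. If a hub occurs before that vertex or within $L'$ steps after it, the step goes to the first hub instead. Let a step have length $\ell$ and load $\mu$. By purity and (2), $\ell=O(\Lambda^{1/10})$. Any out-branch not mentioned below is embedded greedily in $R$.

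*If $\mu+\ell+10\zeta>|H|$,* pad $H$ to that size with out-neighbours of the current vertex having linear out-degree in $R$. By Lemma 4.2(1), we have $3\zeta$-access to the padded set if at most $1000|H|$ vertices were added. Otherwise we have $2|H|$-access, and $\mu>100|H|$. Lemma 5.1 with $m=\mu+4\zeta$ leaves $10\zeta$ vertices, and we are done.

*If not,* apply Lemma 5.2. Suppose the step does not end at a hub. If $\mu+\ell+\zeta>|H|/K_4$, it has covered a constant fraction of $H$. Otherwise, reserve the set from Lemma 4.3 with $k=|H|/K_3$ and $\rho=1/20$. Each new path vertex has $|H|/2K_2$ free out-neighbours in $H$ outside that set. Apply Lemma 3.1(3) to its out-branches off the heavy path. Either a constant fraction of $H$ is covered, or all these branches lie wholly in $H$. Access is preserved in either case.

There are $O(\Lambda^{1/10})$ steps covering a constant fraction of $H$. Together they shrink the out-closure of the current vertex by a factor at most $\exp(O(\Lambda^{2/5}))$. The other steps remove at most $k_0\Lambda^2$ vertices from it in total. So it always has at least $N\exp(-\sqrt\Lambda)$ vertices, and the path does not run out.

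*At a hub $p$,* apply Lemma 3.3 at scale $|H|/\alpha$, with $V=H$, $S=N^+(p)\cap H$ and $t_0=K_1\zeta$. Use the out-branches at $p$ whose out-closures have more than $\Lambda^\kappa$ vertices, with weight one less than that size. Condition (P) holds as $p$ is a robust king, and the weights are small enough as $p$ is a hub. ∎

## 6 Proof of Proposition 4.5

We first embed the trees of a side approximately.

**Lemma 6.1.** *Let $\Lambda^{-2\kappa}\le\delta\le10^{-4}$, and let $W$ be a $\delta$-random subset of a set $V$ of at most $N$ vertices. With high probability, the following holds for every $Y\subseteq V-W$ and every side.*

*Suppose that, for each mark, all but $\delta N$ vertices of $Y$ have $\delta N/20$ supports from it in $V$. Suppose each small tree has at most $\delta^3N$ vertices, and so do the in-branches at their roots in total. If the trees have at most $|Y|-3\delta N$ vertices, they can be embedded in $Y\cup W$.*

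*Proof.* Each non-exceptional vertex has $\delta^2N/50$ supports in $W$, each with $\delta^2N/400$ in- and out-neighbours in $W$. Embed the trees one at a time.

For a small tree, averaging gives such a support with $\delta^2N/100$ free out-neighbours in $Y$. Put the root there, its out-branches in $Y$ and its in-branches in $W$.

For a large tree with port $u_0u_1u_2\dots$, embed the subtree at $u_2$ among the free non-exceptional vertices of $Y$, by (I). Put $u_1$ on a support, and its other branches in $W$.

By (1), we use at most $2\delta^3N$ vertices of $W$, apart from at most $N/\Lambda^{5\kappa}$ for the ports. ∎

*Proof of Proposition 4.5.* Let $P$ be a $\frac12$-random set of the free vertices after the first $k$, and embed the light branches outside it. The random sets below are disjoint parts of $P$, and each is kept free until it is needed.

**(A)** Embed the small trees greedily outside $P$ and the first $k$ vertices. We may assume there is a large tree. Let $N'\ge\Lambda k$ be the number of free vertices that will remain at the end. Take $R$ from Lemma 4.3, with $\rho$ chosen so that $\mathbb E|R|=N'-1000k$, or with $\rho=1/20$ if this is smaller.

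By (M2), Lemma 6.1 with $\delta=100k/N$ embeds the other large trees outside $R$. If $\rho<1/20$, at most $1001k$ free vertices remain outside $R$. Lemma 4.3 now gives the required access.

**(B)** Let $\varepsilon_1\ll\delta\ll\alpha\ll\gamma$, with $\gamma$ much smaller than the constants in one application of Lemma 3.3. Let $E$ be the last hundredth of the order, and put $t_0=10^4k$. Set any fixed parcels aside, and divide the other straight trees into two families $\mathcal U,\mathcal U'$ of about equal size.

Let $W_1,W_2,S$ be $\frac1{20}$-random sets, with $E$ removed from $S$. By (M1) and (M2), the hypotheses of Lemma 3.4 hold for $\mathcal U$. For (P), take $t=s/100$ in (M2), and note that these supports precede their targets. Only $O(t)$ vertices have at most $t$ supports, and $t\ge100k$ exceeds the number of marks, so a union bound applies. We obtain $\mathcal A,R,Z,Z'$.

*Covering $Z'$.* Suppose half of $\mathcal U'$ lies in trees with more than $10\Delta$ vertices. By (1), this is always so for a deep side. Let $U$ be such a tree, and let $X\subseteq Z'$ be the uncovered set.

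If a quarter of $U$ lies in in-branches, use Lemma 3.1(2). Otherwise a quarter of $U$ lies in out-branches of the forest $U'$ formed by the out-branches at its root. Work in a further $\frac1{20}$-random set. By (M3) and averaging, the list contains a vertex $u$ of linear in-degree such that a constant fraction of $X$ has linearly many in-neighbours in $N^+(u)$. Put the root on $u$, and apply the dual of Lemma 3.1(1) to $U'$.

Either way we cover at least $\min\{|U|/4,|X|/K_1\}$ vertices. So trees of total size at most $\gamma N$ cover all but $a$ vertices of $Z'$.

If instead half of $\mathcal U'$ lies in trees with at most $10\Delta$ vertices, use the last form of Lemma 3.3 with $V=Z'$ and three further $\frac1{20}$-random sets. Condition (P) again follows from (M2). The exempt set consists of the vertices of out-degree less than $N/400$, listed in the reverse of a median order of that set. It satisfies the required condition by (M1). It is disjoint from $Z'$, as its vertices have at least $N/3$ in-neighbours in every list. At most $2K_1a$ vertices of $Z'$ remain.

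*Covering $Z$.* If the side is not deep, then $|Z|\le10^4a$, and we discard $Z$. If it is deep, apply Lemma 4.3 to the order without $E$, with $\rho N=k\log N$. Let $H$ be the union of $Z$ and the resulting random set. Then $|H|\le k_0\Lambda^2$, and any anchor has the access required in Lemma 5.4, by Lemma 4.2 if $\zeta=0$. Apply that lemma, using a further $\frac1{20}$-random set for the rest of the parcels. At most $K_5z$ vertices of $H$ remain, or $K_5a$ for out-arborescences.

*Finishing.* Discard the uncovered vertices of $Z\cup Z'$. The slack is still at least $K_2a$. So the free vertices outside $R$ outnumber the unembedded vertices outside $\mathcal A$ by at least $\alpha N$. Embed the latter by Lemma 6.1 and (M2), avoiding $R$ and the first $k$ vertices. Then embed $\mathcal A$ by Lemma 3.4.

**(B′)** Repeat this argument with $E=\varnothing$, taking $S$ among the vertices with $N/200$ free out-neighbours. The hypothesis replaces (M1) and (M2). ∎

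## 7 Proof of Theorem 4.6

Let $T$ be an instance, or, for part (1), a tree with no port and an arbitrary root. In the latter case we ignore all references to stems and readiness, so it is enough to show that $T$ is cheap or absorbing. Let $|F|=N$ and $\Lambda=\Lambda(n)$.

**Large slack.** Suppose $N-n\ge n/\Lambda^{2\kappa}$, in the setting of cheapness or of part (3). If there is no port, then $N-n=w$ may be assumed, so $n/a$ is bounded and Theorem 2.2 applies.

Otherwise apply Lemma 4.4 with $I=F$ and $\rho=(N-n)/10N$. By (I), embed the subtree at $r$ outside $W$, avoiding $\rho N$ vertices at each end of the order. Then complete the stem and its branches in $W$.

In particular, $T$ is cheap if $n\le\Lambda^{2\kappa}b$. We may therefore assume that $n\ge\Lambda^{2\kappa}a$ and $N-n\le K_6n/\Lambda^{2\kappa}$.

Decompose $T$ at scale $n$, and remove from $Q$ the stem vertices before $r$. Call the components attached to $Q$ *out-trees* or *in-trees*, according to the direction of their attaching edge. The cases below depend only on $T$.

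**A large tree $B$ with a bent port.** We show that $T$ is absorbing. Apply Lemma 4.4 with $I=F$ and $\rho=|B|/10N$. The parent $c'$ of $B$ is preceded by a path with $40$ changes of direction, which has at most $n/\Lambda^{8\kappa}$ vertices together with its side branches.

Embed the subtree at $r$, without this part and $B$, by (I) as above, and complete the stem. Put $c'$ on a vertex of $W$ with $|W|/5$ in- and out-neighbours in $W$. Embed the preceding path by Lemma 2.3, and the side branches greedily, all in $W$. Now $c'$ is ready for the remaining $|B|+w$ vertices, and induction applies.

From now on, all large trees have directed ports. Let $f^+$ be the total size of the in-branches at the roots of small out-trees, and define $f^-$ dually.

### 7.1 Trees with many reversed branches

Suppose $\max\{f^+,f^-\}\ge\varepsilon_1n$. We show that $T$ is absorbing. Most roots will be placed in one small set $\Pi$, as in a single step of the allocation in [4, Section 4].

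**Lemma 7.1.** *Let $1/N\ll\delta'\ll\delta\ll\eta$, and let $M'$ be a set of at least $\eta N/10$ vertices in an $N$-vertex tournament. There are $\Pi\subseteq M'$ with $\delta'N\le|\Pi|\le\delta N$, and disjoint sets $V^+,V^-$ avoiding $\Pi$, such that the following statements and their duals hold.*

1. *Each vertex of $\Pi$ dominates all but $\delta N$ vertices of $V^+$.*
2. *Each vertex of $V^+$ is dominated by half of $\Pi$.*
3. *If $Y\cap V^-=\varnothing$ and $|Y|\ge\delta N$, then all but $|\Pi|/100$ vertices of $\Pi$ have $\delta'N$ out-neighbours in $Y$.*

*Proof.* The regularity lemma for digraphs [2] gives, for $\varepsilon'\ll\delta$, a partition of all but $\varepsilon'N$ vertices into boundedly many equal clusters, at least $1/\varepsilon'$ in number, with all but an $\varepsilon'$ fraction of the pairs $\varepsilon'$-regular. Some cluster $\Pi_0$ has an $\eta/20$ fraction of its vertices in $M'$, and is regular with all but a $\sqrt{\varepsilon'}$ fraction of the clusters.

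Let $V_0^+$ be the union of those regular clusters with edge density less than $\delta/10$ towards $\Pi_0$, and define $V_0^-$ dually. Let $\Pi$ consist of the vertices of $\Pi_0\cap M'$ satisfying (1) for $V_0^+$ and its dual for $V_0^-$. Delete from $V_0^\pm$ the at most $\varepsilon'N$ vertices violating (2).

A set $Y$ as in (3) contains a $\delta/2$ fraction of some cluster which is regular with $\Pi_0$ and receives density at least $\delta/10$ from it. This gives (3). ∎

By considering two successive thresholds, we can choose
$$1/\Lambda_0\ll\eta'\ll\delta\ll\alpha\ll\gamma\ll\beta\ll\gamma_1\ll\rho\ll\phi\ll\eta\le\varepsilon_1/2$$
so that neither of $f^\pm$ lies in $(\eta'N,\eta N)$. Call the small out-trees *central* if $f^+\ge\eta N$, and the small in-trees central if $f^-\ge\eta N$. The other trees are *outer*.

Let the outer in-trees and out-trees have $m^-$ and $m^+$ vertices. Obtain $M$ from a median order of $F$ by removing the first $m^-+\gamma_1N$ and the last $m^++\gamma_1N$ vertices. Then $|M|\ge\eta N/2$. Begin the stem by Lemma 4.4 with parameter $\delta$, and reserve $\delta$-random sets for that lemma and for Lemma 6.1.

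**Good vertices.** Reserve disjoint $\beta$-random sets $W_1,W_2,S$, restricting $S$ to vertices of in- and out-degree at least $\beta N$. Call $v$ *good* if, for each $s\in[a,N]$, all but $s/10$ in-neighbours of $v$ have $\beta^4s/j(s)^2$ out-neighbours in $N^+(v)\cap S$, and the dual statement holds.

Fix $x$, and consider its out-neighbours of in- and out-degree at least $\beta N$. For each $t'$, at most $2t'+1$ of them dominate at most $t'$ others. So, for the relevant $t$, the expected number of them with fewer than $t$ out-neighbours in $N^+(x)\cap S$ is at most $10t/\beta$. Apply Markov's inequality and sum over dyadic $s$. We may thus assume that all but $10\beta N$ vertices are good.

By the same count, all but $10\phi N/\eta^3$ vertices $u\in M$ share $2\phi N$ out-neighbours in $M$ with all but $\eta^3N$ vertices of $M$. Let $M'$ consist of those $u$ which are also good, free and unreserved, and have in- and out-degree at least $|M|/10$ in $M$.

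Apply Lemma 7.1, and put $M^+=M-V^-$ and $M^-=M-V^+$. Both sets have at least $\eta N/25$ vertices. All but $\eta^3N$ vertices of $M$ dominate $\phi N$ vertices of $M^+$, by comparison with any one vertex of $\Pi$.

**Embedding $Q$.** The *out-mass* and *in-mass* of a family of trees are the total sizes of the out-branches and in-branches at their roots. Let $o$ be the out-mass of the central out-trees, and $i$ the in-mass of the central in-trees. We impose the dual conditions on $M'$ as well, so by duality there are two cases.

*Case 1: $|M^+|\le o+\rho N$.* Choose a family $\mathcal C$ of central out-trees with out-mass $|M^+|-2\rho N$, up to one tree, in decreasing order of the ratio of in-mass to out-mass. Its in-mass is at least $\eta^2N/30$. So $Q$ and the other central trees have at most $|M\cap V^-|-\eta^2N/40$ vertices. By (I), embed them among the good unreserved vertices of $M\cap V^-$ which dominate $\phi N$ vertices of $M^+$.

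*Case 2: $|M^+|>o+\rho N$ and $|M^-|>i+\rho N$.* We may assume $f^+\ge\eta N$. Let $\mathcal C$ consist of all the central trees. Embed $Q$ among the vertices of $\Pi$ with in- and out-degree at least $|\Pi|/10$ in $\Pi$.

In both cases $Q$ lies on good vertices of $M$, and each tree of $\mathcal C$ has $|\Pi|/10$ choices in $\Pi$ for its root. Complete the stem and its branches.

Choose out-trees of $\mathcal C$ of total size about $\beta N$, each having in-mass at least $\eta^3$ times its size. Apply the dual of Lemma 3.4 to them, with $E=\varnothing$ and $t_0=a$, obtaining $\mathcal A,R,Z$.

Embed the outer out-trees by Lemma 6.1, in the last $m^++3\delta N$ free vertices outside $R$, $Z$ and the $\delta$-random sets. These all come after $M$, so (M2) applies. Treat the outer in-trees dually.

**Balancing.** Let $Y$ be the set of free vertices outside $R\cup Z\cup\Pi$. Let $o'$ and $i'$ be the out-mass and in-mass of the unembedded trees outside $\mathcal A$. Then $|Y|\ge o'+i'+\alpha N/2$. We will arrange that
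$$|Y-V^-|\ge o'+\alpha N/10\qquad\text{and}\qquad|Y-V^+|\ge i'+\alpha N/10.\tag{3}$$
At most one of these inequalities fails. While the second fails, we embed out-trees wholly in $Y\cap V^+$. When it first holds, it is nearly tight, so the first inequality holds too. We check that this process can continue.

In Case 1, the first inequality holds initially. Also $o'\ge|M^+|-3\rho N$ and $|Y-M|\le4\gamma_1N$. If the second inequality fails, then $|Y\cap V^+|\ge o'$. Hence $|M^+-V^+|\le4\rho N$, and the inequality fails by at most $4\rho N$. So each vertex of $Q$ dominates $\phi N/2$ vertices of $Y\cap V^+$. Using trees with in-mass at least $\eta^3$ times their size, we need only $5\rho N/\eta^3$ of these vertices.

In Case 2, $|Y\cap V^+|\ge\alpha N/4$ while the second inequality fails, so Lemma 7.1(1) gives room. The out-trees do not run out, since then we would have $i'\le i<|M^-|-\rho N$. A failure of the first inequality is treated dually.

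By (3), there are disjoint sets $Y^+\subseteq Y-V^-$ and $Y^-\subseteq Y-V^+$ with at least $o'+\alpha N/10$ and $i'+\alpha N/10$ vertices. For each remaining tree outside $\mathcal A$, Lemma 7.1(3) gives an image for its root in $\Pi$ with $\delta'N$ free out-neighbours in $Y^+$ and $\delta'N$ free in-neighbours in $Y^-$. Embed its branches there. By (1), the roots use a negligible part of $\Pi$. Finally, embed $\mathcal A$ by Lemma 3.4.

### 7.2 The remaining trees

We may now assume that $f^\pm<\varepsilon_1n$. Thus the out-trees form a side if they have at least $\varepsilon n$ vertices, and dually for the in-trees. We choose parcels away from the port, and enlarge $Q$ to contain any starting point in use.

**Both families have at least $\varepsilon n$ vertices.** We show that $T$ is absorbing. If one side has type A and an absorbing chosen tree, give that side slack $0$ and the other side slack $w$. Otherwise give each side slack $w/2$.

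Divide a median order of $F$ provisionally into two intervals of the corresponding sizes. Let $I$ be the first interval if the stem ends with an edge into $r$, and the second otherwise. Begin the stem by Lemma 4.4 with $\rho=\varepsilon/100$, avoiding the vertices nearest the boundary. Assign each branch at a stem vertex already embedded to an interval containing half of the relevant neighbourhood. Assign the other stem branches to $I$.

The exact boundary is now determined. Embed $Q$ there by Lemma 2.6, with $q$ and $p$ the anchors of the in-side and the out-side, taken equal if either is missing. The path between them is good, by the choice of the cuts and starting points. Complete the stem to a neighbour of $r$ in $I$. By Lemma 4.2(3), both sides are $0$-anchored, and the stem branches are light.

A side with slack $w$ can be embedded by Proposition 4.5, Lemma 4.2 and induction. So can a side with slack $w/2$, as any chosen tree is then cheap. If a side has slack $0$, embed it last. Apply Proposition 4.5(A), and add the $w$ vertices left by the other side. By Lemma 4.2(2) the anchor has $2w$-access to the free set, and its tree is absorbing.

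**One family has fewer than $\varepsilon n$ vertices.** By duality, let this be the in-trees. This is the only case that arises for part (3).

If the out-side has type A, we show that $T$ is cheap or absorbing according as its chosen tree is, taking $\zeta=z$ or $\zeta=2w$. If it has type B, we show that $T$ is cheap, taking $\zeta=z$. For part (3), take $\zeta=a$.

If the port is bent, let $r$ dominate its predecessor. Let $Q^*$ be the in-closure of $Q$, without $c$. Call $Q^*$ *negligible* if either

- the side has type A and $K_6(|Q^*|+\zeta)\le N/\Lambda^{\kappa+2}$, or
- the side has type B, $\Lambda>\Lambda_0^{10}$ and $K_6(|Q^*|+\zeta)\le k_0$.

In each subcase below, $Q^*$ is embedded on vertices of out-degree at least $N/K_2$. A backward or bent stem is then joined to an out-neighbour of $r$ by Lemma 4.4, with $\rho=1/100$, avoiding the $O(\varepsilon N)$ vertices reserved for $Q^*$. The unembedded branches at the stem and at $Q^*-Q$ have at most $2\varepsilon N$ vertices, and are light.

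*Subcase 1: $Q^*$ is not negligible.* Apply Lemma 5.1 with $H=F$, with $p$ the anchor if there is one, and without the initial path unless the port is forward. Take $m=\mu+b_0$ for type A and $m=\mu+2\zeta$ for type B. For type A, $\mu$ is much larger than $\zeta$. In both cases $\Lambda\le(2\Lambda(m))^{10}$, so $Q$ is small enough.

Embed the postponed trees at once if $\theta\le1000k$. Otherwise they are light, together with their out-branches. The side is now $0$-anchored in the final interval starting at its first mark, where the vertices before $p$ are regarded as used.

For type B, at most $2\zeta+a$ free vertices are lost before $p$, and Proposition 4.5(B) applies. For type A, apply Proposition 4.5(A), and add the at most $b_0+a$ free vertices before $p$ by Lemma 4.2(2). The anchor has $\zeta$-access to all the free vertices, and the slack is unchanged, so induction applies.

*Subcase 2: $Q^*$ is negligible, and the side has type A or is deep.* Apply Lemma 5.3, with $H$ the first $k$ vertices of a median order of $F$, and $p$ the anchor if there is one. The side is then $\zeta$-anchored. Apply Proposition 4.5, followed by induction for type A. Again, neither $\zeta$ nor the slack has changed.

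*Subcase 3: $Q^*$ is negligible, and the side has type B and is not deep.* Here $k_0\le a^{1.01}$ and $\log N\le2(\log a)^5$. We need a set $H$ whose vertices have their supports outside $H$.

We use the following consequence of Brouwer's theorem [12, Lemma 2.2]. Let $f_v$, $v\in F$, be continuous functions on the set of $\omega\in[0,1]^F$ with a given sum. Then there is an $\omega$ with $f_v(\omega)\ge f_x(\omega)$ whenever $\omega_v>0$ and $\omega_x<1$.

Let $F'$ be the set of vertices of out-degree at least $N/100$. Take the sum to be $2k_0$, and put
$$f_v(\omega)=\sum_{u\in N^+(v)\cap F'}(1-\omega_u).$$
Put each $v$ into $H$ independently with probability $\omega_v$. With high probability, $k_0\le|H|\le3k_0$, and each $d(v)=|N^+(v)\cap F'-H|$ is within $a^{0.6}$ of $f_v(\omega)$. Hence $d(v)\ge d(x)-2a^{0.6}$ whenever $v\in H$ and $x\notin H$. In particular, $d(v)\ge N/3$.

Fix $v\in H$ and $t\ge a$. Suppose an in-neighbour $x\in F'-H$ of $v$ has fewer than $t$ supports from $v$ in $F'-H$. Then $x$ has at most $t+2a^{0.6}$ out-neighbours in $N^-(v)\cap F'-H$. So there are at most $3t$ such $x$. At most $2t$ out-neighbours of $v$ in $F'-H$ have fewer than $t$ such supports, while vertices outside $F'$ have at least $N/4$. Thus all but $10t$ vertices of $F-H$ have $t$ supports from $v$ in $F'-H$.

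Let $P_0$ be a $\frac12$-random subset of $F-H$. Embed $Q^*$ by Lemma 5.3, with $p$ the starting point if there is one. Then cover all but $K_5\zeta$ vertices of $H$ by Lemma 5.4, with $R$ the free vertices outside $H\cup P_0$. Discard the rest of $H$.

Only stem vertices have been used in $P_0$, and there are far fewer than $a$ of them. So the hypothesis of Proposition 4.5(B′) holds, and the rest of $T$ can be embedded.

This completes the induction, and proves Theorem 4.6 and Theorem 1.1. ∎
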